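\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Open Problem}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\MM}{MM}
\newcommand{\tO}{\tilde O}
\newcommand{\Y}{\mathcal Y}
\newcommand{\APC}{\textsf{APC}}
\newcommand{\APVC}{\textsf{APVC}}
\newcommand{\APMF}{\textsf{APMF}}
\newcommand{\kAPC}{\textsf{$k$-APC}}

\title{All-Pairs Connectivity in Directed Graphs in Subquartic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

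\begin{document}
\maketitle

\begin{abstract}
The \textsf{All-Pairs Connectivity} (\APC) problem asks for the maximum number of edge-disjoint paths between every ordered pair of vertices in an $n$-vertex directed graph. In its bounded version \kAPC, values above $k$ are reported as $k$. Akmal and Jin [ICALP 2023] solved \kAPC{} in $\tO((kn)^\omega)$ time, where $\omega$ is the matrix multiplication exponent. For \APC{} in dense graphs, no bound below $n^{4+o(1)}$ was known, even if $\omega=2$.

Our first result solves \kAPC{} in $\tO(k^2n^\omega)$ time for $k\le n$, and faster with rectangular matrix multiplication. This answers a question of Akmal and Jin.

Our main result breaks the quartic barrier. We give a randomized algorithm that computes the maximum flow value and a minimum cut for all pairs in a directed graph with polynomially bounded integer capacities, in $n^{11/3+o(1)}$ time. This covers \kAPC{} for every polynomially bounded $k$, and answers a question of Trabelsi. The exponent $11/3$ uses recent bounds for rectangular matrix multiplication, but any bound $\omega<3$ makes the algorithm subquartic.

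For vertex capacities, and hence for \textsf{All-Pairs Vertex Connectivity}, we improve the running time to $n^{57/16+o(1)}$.
\end{abstract}

\section{Introduction}

Let $G$ be a directed graph with $n$ vertices and $m$ edges. The \emph{connectivity} $\lambda(s,t)$ is the largest number of edge-disjoint paths from $s$ to $t$. If the edges have capacities, $\lambda(s,t)$ denotes the maximum flow value. One such value can be found in $m^{1+o(1)}$ time \cite{CKL}. Finding all of them is the \textsf{All-Pairs Connectivity} (\APC) problem, or \textsf{All-Pairs Max-Flow} (\APMF) in the capacitated case.

In undirected graphs these problems take $n^{2+o(1)}$ time \cite{ALPS}. In directed graphs we can treat each pair separately, in $n^2m^{1+o(1)}$ time, or solve \APC{} algebraically, in $\tO(m^\omega)$ time \cite{CLL}. On dense graphs neither bound is below $n^4$.

This motivates the \kAPC{} problem, which asks only for the values $\min(k,\lambda(s,t))$. Akmal and Jin \cite{AJ} solved it in $\tO((kn)^\omega)$ time. They solved the analogous problem for vertex connectivity in $\tO(k^2n^\omega)$ time, and asked whether edge connectivity can be handled equally fast.

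\begin{problem}\label{prob:k}
Is there an $\tO(k^2n^\omega)$ time algorithm for \kAPC?
\end{problem}

A positive answer would still not beat $n^4$ when $k=n$. Indeed, the algebraic algorithms write down a $k\times k$ matrix for every pair. Trabelsi \cite{Tra} recently showed that the answers to \APMF{} can be \emph{verified} in $O(n^{3.614})$ time, and asked about computing them.

\begin{problem}\label{prob:flow}
Is there an $O(n^{4-\varepsilon})$ time algorithm for \APMF{} in dense directed graphs, for some $\varepsilon>0$?
\end{problem}

To our knowledge, this was open even for \APC{} and for \textsf{All-Pairs Vertex Connectivity} (\APVC), where the paths must be internally vertex-disjoint.

\subsection{Our Contribution}

We answer both questions positively. Write $\MM(a,b,c)$ for the cost of multiplying an $a\times b$ matrix by a $b\times c$ matrix, and $\omega(a,b,c)$ for the exponent of $\MM(n^a,n^b,n^c)$. All our algorithms are randomized and correct with high probability.

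\begin{theorem}\label{thm:k}
\kAPC{} can be solved in $\tO\big(kn^\omega+\MM(kn,n,kn)+k^\omega n^2\big)$ time. For $k\le n$ this is $\tO(k^2n^\omega)$.
\end{theorem}

For $k=n^\kappa\le n$, current bounds (Proposition~\ref{prop:mm}) give the exponent $\max\{(3+\kappa)^2/4,\ 2+9\kappa/4\}$, compared with $9(1+\kappa)/4$ for \cite{AJ}. By vertex splitting, the same bound holds for bounded vertex connectivity.

Our main theorem has no dependence on $k$.

\begin{theorem}\label{thm:flow}
Fix $0<\kappa\le1/3$ and $0<\pi\le 2$. Given a directed graph with integer capacities at most $n^{O(1)}$ and a list of $n^\pi$ pairs, we can compute the maximum flow value and a minimum cut for every listed pair in time
\[
n^{\max\{2+\pi-\kappa,\ 2\kappa+\omega(1,1-\kappa,\pi)\}+o(1)}.
\]
In particular, \APMF, \APC{} and \kAPC{} can be solved in $n^{11/3+o(1)}$ time.
\end{theorem}

The last sentence takes $\kappa=1/3$ and uses $\omega(1,2/3,2)=3$, from the recent work \cite{Uzn,OAI}. The subquartic bound does not depend on that work. Since $\omega(1,1,2)\le\omega+1$, the choice $\kappa=1-\omega/3$ gives $n^{3+\omega/3+o(1)}$ time. For a single source ($\pi=1$, $\kappa=0.317$), Theorem~\ref{thm:flow} and Proposition~\ref{prop:mm} give $O(n^{2.69})$ time.

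\begin{theorem}\label{thm:vertex}
In directed graphs, \APVC{} and \APMF{} with polynomially bounded integer vertex capacities can be solved in $n^{2+\omega(1,1,2)/2+o(1)}\le n^{57/16+o(1)}$ time.
\end{theorem}

\subsection{Comparison to Previous Results}

\subsubsection*{Conditional Lower Bounds}
Under the \textsf{4-Clique Conjecture}, \APVC{} and \APC{} need $n^{\omega(1,1,2)-o(1)}$ time \cite{AGI}, where $\omega(1,1,2)\le25/8$. We do not reach this bound, nor do we show that it is unattainable. The same reduction suggests that subquartic algorithms must use fast matrix multiplication.

\subsubsection*{Algebraic Algorithms}
Theorem~\ref{thm:k} specializes the low-rank encoding of \cite{AJ}, which builds on \cite{CLL}; see also \cite{Akm}. Recovering the inverse of a structured matrix by one rectangular product is an idea of Casacuberta and Kyng \cite{CK}.

\subsubsection*{Additional Related Work}
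The work closest to Theorem~\ref{thm:flow} is the verifier of \cite{Tra}. It checks vertex potentials for all pairs together by rectangular matrix multiplication, following \cite{Mat}. We use such products to find the potentials.

Our descent is an $\ell_1$ interior point method \cite{CKL} in the dual form of \cite{BCK}, whose data structure we use as a black box, as do \cite{Li,LW}. Reweighting a barrier so that the work depends on $n$ rather than $m$ goes back to \cite{LS14}, and \cite{BLL} combines this with sampling and expander decompositions. That bipartite matching needs only $\tO(n)$ set queries was shown in \cite{BBE}, by cutting planes. We also borrow constraint sampling \cite{Cla}, well-separated pairs \cite{CKo}, and buffered updates \cite{San}.

\subsection{Organization}
Section~\ref{sec:prelim} lists the results we use, and Section~\ref{sec:overview} outlines the proofs. Sections~\ref{sec:toeplitz} and~\ref{sec:kalg} prove Theorem~\ref{thm:k}. Sections~\ref{sec:frames}--\ref{sec:flowalg} prove Theorem~\ref{thm:flow}, and can be read independently of those two sections. Section~\ref{sec:vertex} proves Theorem~\ref{thm:vertex}, and Section~\ref{sec:conclusion} gives open questions.

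\section{Preliminaries}\label{sec:prelim}

\paragraph*{Graph Assumptions}
Graphs have no loops. In \kAPC{} we assume $k\le n^{O(1)}$, and keep at most $k$ parallel edges from any vertex to another. ``With high probability'' (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$. All numbers we store have polylogarithmically many bits. We write $(x)_+=\max(x,0)$.

\paragraph*{Matrix Computation}
The function $\omega(a,b,c)$ is symmetric. Algorithms over $\mathbb Q$ apply to integer matrices and modulo all large primes. The next result is needed only to evaluate our exponents.

\begin{proposition}[{\cite[Theorem 1.1]{Uzn}}]\label{prop:mm}
Let $a\ge b\ge c>0$. If $c\le ab/(a+b)$, then $\omega(a,b,c)=a+b$. Otherwise $\omega(a,b,c)\le(ab+bc+ca)^2/(4abc)$.
\end{proposition}

\begin{proposition}[\cite{BJMS}]\label{prop:struct}
Let $N$ be an invertible $d\times d$ matrix over a field of sufficiently large size $d^{O(1)}$, and let $J$ be the down-shift matrix. Given $d\times a$ matrices $X,Y$ with $N-JNJ^\top=XY^\top$, we can find $d\times O(a)$ matrices $X',Y'$ with $N^{-1}-J^\top N^{-1}J=X'Y'^\top$, in $\tO(a^{\omega-1}d)$ expected field operations.
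\end{proposition}

\paragraph*{Graph Computation}
In the next two results, all sizes and weights lie between $n^{-O(1)}$ and $n^{O(1)}$, and gradients have absolute value at most $n^{O(1)}$.

\begin{proposition}[\cite{LS21}, with uniform demands]\label{prop:exp}
There is $\beta=n^{o(1)}$ with the following property. Given $\phi>0$ and an undirected graph with $\nu$ vertices and $m$ edges, we can partition its vertices in $(\nu+m)n^{o(1)}$ time so that at most $\beta\phi\nu$ edges join different parts, and for every part $X$ and $A\subseteq X$, at least $\phi\min(|A|,|X\setminus A|)$ edges join $A$ to $X\setminus A$.
\end{proposition}

\begin{proposition}[{Min-ratio cuts \cite[Definition 5.2 and Theorem 5.4]{BCK}}]\label{prop:ratio}
For some $\alpha=n^{o(1)}$ and any $\epsilon>0$, there is a deterministic data structure that maintains an undirected multigraph with edge weights $u_e$, a gradient $\gamma\perp\mathbf 1$, and vertex potentials $y$, as follows. Write $\|\delta\|=\sum_{e=ab}u_e|\delta_a-\delta_b|$.
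\begin{itemize}
\item It supports inserting and deleting edges, moving gradient between two vertices, and reading a potential.
\item After each update it implicitly holds a vertex set $A$. It reports $\langle\gamma,\mathbf 1_A\rangle$ and a number $u\ge\|\mathbf 1_A\|$, whose \emph{ratio} satisfies
$\langle\gamma,\mathbf 1_A\rangle/u\le\alpha^{-1}\min_\delta\langle\gamma,\delta\rangle/\|\delta\|$.
\item A \emph{toggle} by $0<\eta\le1/u$ adds $\eta\mathbf 1_A$ to $y$, up to a common shift. It returns a list containing every edge $e=ab$ for which $u_e(y_a-y_b)$ has changed by at least $\epsilon$ since $e$ was inserted or last listed.
\end{itemize}
The amortized time is $n^{o(1)}$ per initial edge, operation, and listed edge. On average, a toggle lists $n^{o(1)}/\epsilon$ edges.
\end{proposition}

\paragraph*{Probability}
If $X$ is a sum of independent indicators and $h\ge1$, the Chernoff bound says that with probability at least $1-e^{-h}$,
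\begin{equation}\label{eq:chernoff}
|X-\mathbb EX|=O\big(\sqrt{h\,\mathbb EX}+h\big),\quad\text{and so}\quad \tfrac12\mathbb EX-O(h)\le X\le\tfrac32\mathbb EX+O(h).
\end{equation}

\section{Proof Overview}\label{sec:overview}

\subsection{Bounded Connectivity}
The algorithm of \cite{AJ} inverts a $kn\times kn$ matrix to which each edge contributes a random $k\times k$ block of rank one. It then reads the connectivities off the ranks of small matrices.

\subsubsection*{Our Improvement}
We make each rank-one block Toeplitz. The whole matrix then has displacement rank $O(n)$, so it can be inverted faster. Such blocks are still generic enough, because the $k$ Fourier projections are Toeplitz and mutually orthogonal, and can be assigned to $k$ edge-disjoint paths.

\subsection{Maximum Flow}
We run one flow computation per pair. If each of them asks for the product of the adjacency matrix with a vector, one rectangular product answers them all. With buffering, each computation can then list the neighbors of a vertex in a changing set in sublinear amortized time. So we need a flow algorithm that changes its sets only $n^{1+o(1)}$ times, and otherwise touches a subquadratic number of edges.

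\subsubsection*{Our Improvement}
We minimize the convex function $f(y)=\sum_{e=(u,v)}c_e(y_u-y_v)_+$, halving the error in each phase. A phase starts from a \emph{frame}: a cover of the edges by rectangles $S\times T$ of total size $n^{1+o(1)}$, each with a length scale. The frame guarantees that near-optimal vectors are, on average, almost constant on each rectangle at its scale. As a result, the potentials rounded to these scales change only $n^{1+o(1)}$ times during a descent.

An edge contributes a known linear function to $f$ until its two potentials cross. We ignore it until the rounded potentials say that a crossing is near. Two devices keep the number of such edges small. Random shifts of the crossing points let a few edges hold back the rest. Edges of small capacity are sampled, at a rate governed by a parameter $K$. The sampling error at a vertex is harmless until it has $K^2$ sampled edges. At that point we \emph{open} the vertex and treat its edges exactly. We find about $Kn$ sampled edges and open about $n/K$ vertices, and $K=n^{1/3}$ balances the costs.

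The next frame is built in $O(\sqrt{\log n})$ stages. Each stage puts a barrier on a sample of the edges not yet covered. An expander decomposition of this sample then covers most of them.

\section{Toeplitz Encoding}\label{sec:toeplitz}

Take a large prime $p=(kn)^{O(1)}$. For each edge $e$, choose $x_e,y_e\in\mathbb F_p$ uniformly at random, and define the $k\times k$ matrix
\[
T_e[i,j]=x_e\,y_e^{\,k-1+j-i}.
\]
It is Toeplitz and has rank at most one. Let $N$ be the $n\times n$ array of $k\times k$ blocks whose diagonal blocks are $I$, and whose $(u,v)$ block is $-\sum_eT_e$, summed over the edges from $u$ to $v$. For vertex sets $S,T$, let $N[S,T]$ be the corresponding array of blocks.

\begin{lemma}\label{lem:toeplitz}
For $s\ne t$, with probability at least $1-6k^3n/p$, the matrix $N$ is invertible and $\rank N^{-1}[s,t]=\min(k,\lambda(s,t))$.
\end{lemma}
\begin{proof}
Let $(S,T)$ be a minimum $(s,t)$-cut. As polynomials in the $x_e$ and $y_e$, both $\det N$ and $\det N[S,S]$ have constant term $1$ and degree at most $2k^2n$. Suppose that neither evaluates to zero. From $NN^{-1}=I$ we get
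\[
N^{-1}[S,T]=-N[S,S]^{-1}\,N[S,T]\,N^{-1}[T,T].
\]
Each cut edge contributes rank at most one to $N[S,T]$. Hence $\rank N^{-1}[s,t]\le\min(k,\lambda(s,t))$.

For the other direction, let $d=\min(k,\lambda(s,t))$, and take $d$ edge-disjoint simple paths from $s$ to $t$, with adjacency matrices $A_1,\dots,A_d$. Let $\zeta$ be a primitive $k$-th root of unity in an extension of $\mathbb F_p$. The matrices $\Pi_a[i,j]=\zeta^{a(j-i)}/k$ for $1\le a\le k$ are mutually orthogonal projections of rank one. On path $a$, set $y_e=\zeta^a$ and $x_e=y_e^{1-k}/k$, so that $T_e=\Pi_a$. Set $x_e=0$ on all other edges. Since each $A_a$ is nilpotent,
\[
N=I-\sum_aA_a\otimes\Pi_a,\qquad N^{-1}=I+\sum_a\sum_{i\ge1}A_a^i\otimes\Pi_a .
\]
Here $N^{-1}[s,t]=\Pi_1+\dots+\Pi_d$ has rank $d$. So some $d\times d$ minor of the $(s,t)$ block of the adjugate of $N$ is a nonzero polynomial. Its degree is at most $2k^3n$. Apply the Schwartz--Zippel lemma to this minor and to the two determinants.
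\end{proof}

\section{Bounded Connectivity Algorithm}\label{sec:kalg}

\begin{algorithm}[ht]
\caption{Solving \kAPC.}\label{alg:k}
\begin{algorithmic}[1]
\State Build $N$, and find $X',Y'$ with $N^{-1}-J^\top N^{-1}J=X'Y'^\top$.
\State Compute $X'Y'^\top$, and recover $N^{-1}$ by suffix sums along its diagonals.
\State For each pair $s\neq t$, output $\rank N^{-1}[s,t]$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:k}]
Algorithm~\ref{alg:k} is correct w.h.p.\ by Lemma~\ref{lem:toeplitz} and a union bound.

Each block of $N$ has $2k-1$ diagonals, whose values are sums of at most $k$ terms. So $N$ can be built in $O(k^2n^2)$ operations. The $(i,j)$ entry of $N-JNJ^\top$ is $N[i,j]-N[i-1,j-1]$, which vanishes unless $i$ or $j$ is the first index of a block. This matrix is therefore supported on $n$ rows and $n$ columns, and we can read off a factorization of inner dimension $2n$. By Proposition~\ref{prop:struct}, step 1 takes $\tO(k^2n^2+kn^\omega)$ time.

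The $(i,j)$ entry of $X'Y'^\top$ is $N^{-1}[i,j]-N^{-1}[i+1,j+1]$, where entries out of range are zero. So step 2 is valid, and takes $\tO(\MM(kn,n,kn))$ time. Step 3 takes $\tO(k^\omega n^2)$ time. Finally, $\MM(kn,n,kn)=O(k^2n^\omega)$, and $k^\omega n^2\le k^2n^\omega$ when $k\le n$.
\end{proof}

\section{Encoding Cuts by Frames}\label{sec:frames}

Fix a pair $(s,t)$. By writing capacities in binary, we may assume that every capacity is one of $O(\log n)$ powers of two, and that parallel edges have distinct capacities. Let $g_0\ge1$ be a power of two that bounds the total capacity, with $g_0\le n^{O(1)}$. Add edges $(t,u)$ and $(u,s)$ of capacity $g_0$ for all $u\notin\{s,t\}$. These edges cross no $(s,t)$-cut in the forward direction.

For $e=(u,v)$ put $z_e(y)=y_u-y_v$. On $\Y=\{y\in\mathbb R^V:y_s=1,\ y_t=0\}$, define
\[
f(y)=\sum_ec_e(z_e(y))_+,\qquad \gap(y)=f(y)-\lambda,\qquad\text{where }\lambda=\lambda(s,t).
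\]
Clipping $y$ to $[0,1]$ increases no term of $f$, and makes the terms of the added edges vanish. After clipping, $f$ is the average capacity of the cuts $\{u:y_u>x\}$ for $x\in[0,1)$. Thus $\min f=\lambda$, and
\begin{equation}\label{eq:box}
\gap(y)\ge g_0\sum_u\operatorname{dist}(y_u,[0,1]).
\end{equation}
If $\gap(y)<1$, then by integrality one of those cuts is a minimum cut.

\paragraph*{Parameters}
The algorithm has integer parameters $1\le K,\Delta\le n$. Until Section~\ref{sec:vertex}, we take $\Delta=K^2$. Let $C$ be a large constant, on which the constants in $O(\cdot)$ will not depend. Set $H=C\lceil\log n\rceil$ and $D=2^{\lceil\sqrt{\log n}\rceil}$. Choose $L=O(\sqrt{\log n})$ so that $D^L$ exceeds the number of edges. With $\beta$ from Proposition~\ref{prop:exp}, put
\[
P=H^{2L+2},\qquad Q=D\beta PH^4,\qquad Z_0=2\cdot10^4\,PQH^2Kn,\qquad Z=CDZ_0 .
\]
Thus $P,Q=n^{o(1)}$ and $Z_0,Z=Kn^{1+o(1)}$.

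\paragraph*{Rectangles}
We keep a growing set of \emph{open} vertices, initially $\{s,t\}$. An edge is open if one of its endpoints is open.

A \emph{rectangle} $R=(S,T,c)$ consists of two sets of vertices and a capacity $c=c_R$. Its edges $E(R)$ are the edges of capacity $c$ from $S$ to $T$. Its vertex set $V(R)$ is the disjoint union of $S$ and $T$, so a vertex may have two copies. A \emph{cover} is a family of rectangles on non-open vertices that contains each non-open edge exactly once. The \emph{ply} of a family is the largest number of copies of one vertex. Deleting newly opened vertices from a cover leaves a cover.

The \emph{spread} of $y$ on $R$ is
\begin{equation}\label{eq:spread}
\spr_R(y)=\min_{x}\sum_{u\in V(R)}|y_u-x|=\int_{\mathbb R}\min\big(|A_x|,|V(R)\setminus A_x|\big)\,dx,
\end{equation}
where $A_x=\{u\in V(R):y_u>x\}$. This is a seminorm, and deleting vertices cannot increase it.

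\begin{definition}\label{def:frame}
A \emph{frame of accuracy $g$} consists of a point $\bar y\in\Y$ and a cover of ply at most $P$. Each rectangle has a \emph{scale} $\ell_R\in[n^{-O(1)},n^{O(1)}]$ and is labeled \emph{loose} or \emph{tight}. We require:
\begin{enumerate}
\item[(F1)] $\gap(\bar y)\le g$.
\item[(F2)] If $R=(S,T,c)$ is loose, then $\bar y_u-\bar y_v\ge\ell_R$ on all of $S\times T$, or $\bar y_u-\bar y_v\le-\ell_R$ on all of $S\times T$.
\item[(F3)] $\sum_{R\text{ tight}}c_R\,\ell_R\,|E(R)|\le g$.
\item[(F4)] $\sum_R\spr_R(y)/\ell_R\le Qn\,(1+\gap(y)/g)$ for every $y\in\Y$.
\end{enumerate}
\end{definition}

A frame of accuracy $g_0$ is easy to find. Let $\bar y$ be the indicator vector of $s$. For each capacity, take one tight rectangle of scale $1$ on all non-open vertices. Condition (F4) follows from \eqref{eq:box}.

To build a more accurate frame we need two lemmas.

\begin{lemma}[Splitting]\label{lem:split}
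Let $\|y\|_\infty=O(1)$ and $\zeta\ge n^{-O(1)}$. In near-linear time, we can partition $S\times T$ into products of total ply $O(\log n)$, each of one of two kinds:
\begin{itemize}
\item \emph{close}, of length $\ell=\zeta$, with $|y_u-y_v|\le2\zeta$ throughout;
\item \emph{separated}, of some length $\ell\ge\zeta$, with $y_u-y_v$ of constant sign and $\ell\le|y_u-y_v|\le4\ell$ throughout.
\end{itemize}
\end{lemma}
\begin{proof}
For each $i\ge0$, cut the line into the intervals $[a2^i\zeta,(a+1)2^i\zeta)$ with $a\in\mathbb Z$. Call two intervals near if they are equal or adjacent. If the intervals of $y_u$ and $y_v$ are near for $i=0$, assign $(u,v)$ to that pair of intervals. Otherwise use the pair at the largest $i$ for which they are not near. Their indices then differ by $2$ or $3$. Only $O(\log n)$ values of $i$ occur, and each interval is in $O(1)$ pairs.
\end{proof}

The second lemma is proved in Section~\ref{sec:center}.

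\begin{lemma}[Centering]\label{lem:center}
Suppose we have a frame of accuracy $g\in[1,g_0]$, and a second cover of ply at most $P$ whose rectangles are labeled \emph{settled} or \emph{unsettled}. Let $m$ be the number of edges in unsettled rectangles, or $1$ if there are none. Let $r$ be the largest power of two with $r\le\min(1,Z/m)$, and let $\mu=g/(4Hrm)$.

Algorithm~\ref{alg:center} opens some vertices, and returns $\hat y\in\Y$ and edge sets $B'\subseteq B$. The set $B$ is obtained by sampling each unsettled edge independently with probability $r$, and discarding the edges that are open at the end. W.h.p., $|B|\le2rm$, $|B'|\le rm/(8D)$, $\gap(\hat y)\le g/2$, and
\begin{equation}\label{eq:center}
\sum_{e\in B\setminus B'}\frac{\mu\,|z_e(y)|}{|z_e(\hat y)|+\mu r/c_e}=O\big(g+\gap(y)\big)\qquad\text{for all }y\in\Y .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:phase}
From a frame of accuracy $g\in[1,g_0]$, we can w.h.p.\ build a frame of accuracy $g/2$. This takes at most $L$ calls to Algorithm~\ref{alg:center}, and $Kn^{1+o(1)}$ further time.
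\end{lemma}
\begin{proof}
Start the second cover with one unsettled rectangle per capacity, on all non-open vertices. Perform the following \emph{stage} at least once, and repeat it until no unsettled edge remains. Every stage uses the old frame.
\begin{enumerate}
\item Call Algorithm~\ref{alg:center}, and delete the open vertices from all rectangles. We call $\hat y$ the \emph{snapshot} of the stage.
\item Split each unsettled rectangle of capacity $c$ by Lemma~\ref{lem:split}, using $\hat y$ and $\zeta=\mu r/c$.
\item View $B\setminus B'$ as an undirected graph on the disjoint union of the vertex sets of the resulting rectangles. Apply Proposition~\ref{prop:exp} with $\phi=rm/(8D\beta nP)$.
\item Each part is connected, so it lies in one rectangle $(S,T,c)$. The part becomes a settled rectangle, with the kind and length of $(S,T,c)$.
\item Number the parts of $(S,T,c)$ by binary strings of equal length. Let $S_x,T_x$ be the vertices of $S,T$ in parts with prefix $x$. The rectangles $(S_{x0},T_{x1},c)$ and $(S_{x1},T_{x0},c)$ are the new unsettled rectangles. They cover the pairs in different parts.
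\end{enumerate}
The ply starts below $H$, and each stage multiplies it by at most $H^2$. So it is at most $P/H$ during the first $L$ stages.

\emph{The number of stages.} Let $E'$ be the set of unsettled edges after a stage. An edge of $E'\cap B$ is in $B'$ or joins different parts, so $|E'\cap B|\le rm/(4D)$. If $r=1$, then $E'\subseteq B$ and $|E'|\le m/D$. Otherwise $rm>Z/2$. There are only $\exp(O(nP\log n))$ families of ply at most $P$. By \eqref{eq:chernoff} and a union bound over all of them, w.h.p.
\[
|E'|\le\frac{2|E'\cap B|+O(nP\log n)}{r}\le\frac mD .
\]
So the number of stages is some $J\le L$.

\emph{The spread.} Let $R$ be settled in a given stage, with length $\ell$. By expansion and \eqref{eq:spread}, $\phi\spr_R(y)$ is at most the sum of $|z_e(y)|$ over the edges of $B\setminus B'$ in $R$. These edges have $|z_e(\hat y)|+\mu r/c_e\le5\ell$. Summing over the rectangles settled in this stage and using \eqref{eq:center}, we get
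\begin{equation}\label{eq:stagespread}
\sum_R\frac{\spr_R(y)}{\ell}=\frac{O(g+\gap(y))}{\phi\mu}=O(D\beta PH)\,n\Big(1+\frac{\gap(y)}g\Big).
\end{equation}

\emph{The new frame.} Let $\bar y'$ be the average of the snapshots $y^1,\dots,y^J$. By convexity $\gap(\bar y')\le g/2$. Split each settled rectangle of length $\ell$ by Lemma~\ref{lem:split}, using $\bar y'$ and $\zeta=\ell':=\ell/(4J)$. Give all resulting rectangles the scale $\ell'$. Label the separated ones loose and the close ones tight. The ply is at most $P$, and (F1) and (F2) hold. Condition (F4) follows from \eqref{eq:stagespread}, since we lose only a factor $O(J^2\log n)=O(\log^2n)$.

For (F3), first consider edges that were settled in a close rectangle. In one stage, they satisfy $\sum c_e\ell\le m\mu r\le g$. So they contribute at most $g/4$ to $\sum c_e\ell'$ over all stages.

Now let $e$ be a tight edge that was settled in a separated rectangle. Let $a$ and $b$ be the averages over $j$ of $(z_e(y^j))_+$ and $(-z_e(y^j))_+$. Then $\max(a,b)\ge\ell/J=4\ell'$, while $|a-b|=|z_e(\bar y')|\le2\ell'$. So $a-(a-b)_+=\min(a,b)\ge2\ell'$. Summing over these edges gives
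\[
\sum_e2c_e\ell'\le\frac1J\sum_jf(y^j)-f(\bar y')\le\frac g2 .
\]
They too contribute at most $g/4$, which proves (F3) with accuracy $g/2$.
\end{proof}

The new frame has the same $P$ and $Q$ as the old one. Nothing is lost from phase to phase.

\section{Centering Algorithm}\label{sec:center}

In this section we prove Lemma~\ref{lem:center}. We count running time in Section~\ref{sec:flowalg}.

\paragraph*{Pieces}
Intersect each rectangle of the frame with each rectangle of the second cover that has the same capacity. We call the intersections with two nonempty sides \emph{pieces}. They form a cover of ply at most $P^2$, and inherit the scales and labels of both covers. They stay fixed during the call, even when vertices are opened. For a piece $R$, put
\[
q=\frac g{Z_0},\qquad w_R=\frac{\ell_R}{100H},\qquad \theta_R=\frac{qKH}{w_R}=\frac g{200PQn\ell_R},\qquad \err(y)=\frac{g+\gap(y)}{100}.
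\]
A vertex copy in the frame gives rise to at most $P$ copies in pieces. So (F4) implies
\begin{equation}\label{eq:friction}
\sum_R\theta_R\spr_R(y)\le\tfrac12\err(y)\qquad\text{for all }y\in\Y.
\end{equation}

Define the \emph{slack} of $e$ to be $\sigma_e=z_e$ if $e$ is in a loose piece and $z_e(\bar y)>0$, and $\sigma_e=-z_e$ otherwise. Edges in a loose piece $R$ have $\sigma_e(\bar y)\ge\ell_R$. Let $\Lambda$ be the linear function $\sum c_ez_e$, summed over the edges of the first type. Then
\[
f=\Lambda+\sum_ec_e(-\sigma_e)_+ .
\]

\paragraph*{Sampling}
Let $\rho_R$ be the smallest power of two that is at least $\min(1,c_Rw_R/q)$. If $R$ is unsettled and $\rho_R\le r$, call $R$ \emph{raised} and replace $\rho_R$ by $r$. Put $\hat c_R=c_R/\rho_R$. Then
\begin{equation}\label{eq:quantum}
\hat c_Rw_R\le q\ \text{ if }\rho_R<1,\qquad\text{and}\qquad \hat c_Rw_R\ge q/2\ \text{ if $R$ is not raised}.
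\end{equation}
A piece is \emph{lazy} if it is loose and not raised.

Each edge receives fresh independent random values $\xi_e,\chi_e,j_e$. The first two are uniform in $(0,1]$, to $O(\log n)$ bits. The third is an integer with $\Pr[j_e\ge8+i]=2^{-i}$ for $i\ge0$. An edge of a piece $R$ is \emph{sampled} if $\xi_e\le\rho_R$. It is \emph{marked} if $R$ is unsettled and $\chi_e\le r/\rho_R$. Its \emph{shift} is $\tau_e=j_ew_R$ if $R$ is lazy, and $\tau_e=0$ otherwise.

Each unsettled edge is both marked and sampled with probability $r$. W.h.p., there are at most $2rm$ such edges, and every $j_e$ is at most $H$. We assume these events. In particular $\tau_e\le\ell_R/100$.

\paragraph*{Hinges}
A \emph{hinge} is a function $a_i(x_i(y))_+$ with $x_i$ affine, together with a weight $\mu_i$. The \emph{exact hinge} of $e$ is $c_e(-\sigma_e)_+$. Its \emph{sampled hinge} is $\hat c_R(\tau_e-\sigma_e)_+$. To \emph{reset} a sampled hinge means to replace its shift by zero.

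Sampled hinges of marked edges have weight $\mu$. All other hinges have weight $\mu_0=g/(2HM)\le\mu$. Here $M=Kn^{2+o(1)}/\Delta$ is at least $2Z$, and is fixed in Lemma~\ref{lem:count}. While there are at most $M$ hinges, their total weight $W$ is at most $g/H$.

Let $F$ be the sum of $\Lambda$ and the current hinges. Let $F^0$ be the same function with all shifts replaced by zero. We smooth $F$ by putting
\[
d_i=|x_i|+\frac{2\mu_i}{a_i},\qquad \psi_i=a_i(x_i)_+-\mu_i\ln\frac{a_id_i}{2\mu_i},\qquad \Phi=\Lambda+\sum_i\psi_i .
\]
As a function of $x_i$, the term $\psi_i$ has derivative $\mu_i/d_i$ for $x_i\le0$, and $a_i-\mu_i/d_i$ for $x_i\ge0$. Its second derivative is $\mu_i/d_i^2$. For every real $x'$, it follows that
\begin{equation}\label{eq:psi}
a_i(x')_+-\psi_i'\,x'\ge\frac{\mu_i}{d_i}|x'|,\qquad\text{and}\qquad a_i(x_i)_+-\psi_i'\,x_i=\frac{\mu_i}{d_i}|x_i|\le\mu_i .
\end{equation}

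\paragraph*{The Data Structure}
We use Proposition~\ref{prop:ratio} with $\epsilon=1/(C\alpha)$. Its vertices are those of $G$, with $s$ and $t$ merged, and one \emph{hub} for each lazy piece. We measure potential changes relative to the merged vertex, so $y$ stays in $\Y$. Hubs start at potential zero.

Each nonconstant hinge is an edge of weight $\mu_i/(\mu_0d_i)$. Each vertex of a lazy piece $R$ is joined to its hub by a \emph{monitor} edge of weight $\theta_R/\mu_0$. The gradient is $\nabla\Phi/\mu_0$. We compute the weight and slope of a hinge only when it is created or listed, rounding the slope to within $\epsilon\mu_i/d_i$.

Each vertex $u$ of a lazy piece $R$ also has an integer \emph{level} $\lev_u$ in that piece. Its \emph{deviation} is $|y_u-y_{\rm hub}-\lev_uw_R|$, and is initially at most $w_R/2$. The \emph{rounded slack} $\tilde\sigma_e$ is obtained from $\sigma_e$ by replacing potentials with levels.

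\paragraph*{The Algorithm}
Algorithm~\ref{alg:center} \emph{offers} edges one at a time, each at most once. Offering an open edge has no effect. Any other offered edge is \emph{examined}, and if it is sampled, we create its sampled hinge. As soon as a vertex is incident to $\Delta$ sampled hinges, we open it. We then create the exact hinge of each of its edges that is neither examined nor already exact. Unsampled edges are offered and examined only conceptually.

\begin{algorithm}[ht]
\caption{Centering.}\label{alg:center}
\begin{algorithmic}[1]
\State Set $y=\bar y$. Create the exact hinge of every open edge.
\State Offer, in a fixed order, every edge that is marked or lies in a piece that is not lazy.\label{line:init}
\While{the reported ratio is at most $-1/(4\alpha)$}
\State Toggle by a power of two $\eta\in[\epsilon/(2u),\epsilon/u]$, and update the listed hinges.
\For{each listed monitor, of a vertex $v$ in a piece $R$, with deviation at least $3w_R/4$}
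\State Move $\lev_v$ by one so as to reduce the deviation. (One pass of this loop is a \emph{tick}.)
\State Reset each sampled hinge at $v$ in $R$ that has positive shift and $\tilde\sigma_e=j_e-3$.
\State Offer, in a fixed order, the unoffered edges at $v$ in $R$ with $\tilde\sigma_e=j_e+2$.
\EndFor
\EndWhile
\State Return $\hat y=y$, and the set $B$ of marked sampled edges that are not open.
\State Return the set $B'$ of edges of $B$ that were reset, or lie in a tight piece that is not raised.
\end{algorithmic}
\end{algorithm}

Between two listings, a monitor moves by at most $2\epsilon\mu_0/\theta_R\le w_R/10$. So every deviation is always below $w_R$, and $|\sigma_e-\tilde\sigma_ew_R|\le2w_R$. Initially, edges of lazy pieces have $\tilde\sigma_e\ge100H-2>j_e+2$. A tick changes rounded slacks by at most one. Hence, after line~\ref{line:init},
\begin{equation}\label{eq:dormant}
\sigma_e(y)\ge\tau_e>0\quad\text{up to and including the moment when $e$ is examined or made exact}
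\end{equation}
for every edge $e$ not already handled by then.

\begin{lemma}\label{lem:sampling}
W.h.p., at all times and for all $y\in\Y$,
\[
\Big|\sum_R\ \sum_{e\in E(R)\text{ examined}}\big(\hat c_R\,\mathbf 1[e\text{ sampled}]-c_R\big)(-\sigma_e(y))_+\Big|\le\err(y).
\]
\end{lemma}
\begin{proof}
Fix everything except the $\xi_e$. Pieces with $\rho_R=1$ contribute nothing, so fix a piece with $\rho=\rho_R<1$. Write $-\sigma_e(y)=y_a-y_b$, and say that $e$ \emph{leaves} $A\subseteq V(R)$ if $a\in A$ and $b\notin A$. Fix $A$ with $h:=\min(|A|,|V(R)\setminus A|)\ge1$.

The course of the algorithm depends on $\xi_e$ only from the moment $e$ is examined. So the sampling outcomes of the successive examined edges leaving $A$ form a prefix of a sequence of independent trials with success probability $\rho$. Let $X_i$ be the number of successes in the first $i$ trials. For each $h$ there are $n^{O(h)}$ sets $A$. By \eqref{eq:chernoff}, w.h.p.\ for all $R$, $A$ and $i\le n^{O(1)}$,
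\begin{equation}\label{eq:online}
|X_i-\rho i|=O\big(\sqrt{\rho\, i\,h\log n}+h\log n\big).
\end{equation}

Let $i$ be the current number of examined edges leaving $A$. Each has an endpoint on the smaller side, so $X_i\le\Delta h=K^2h$. Then \eqref{eq:online} gives $\rho i=O(K^2h+h\log n)$, and in turn $|X_i-\rho i|\le KHh$. By \eqref{eq:quantum}, $|\hat c_RX_i-c_Ri|\le\theta_Rh$.

Finally, $(-\sigma_e(y))_+$ is the measure of the set of $x$ for which $e$ leaves $A_x$. Integrating and using \eqref{eq:spread}, the piece contributes at most $\theta_R\spr_R(y)$ in absolute value. Now apply \eqref{eq:friction}.
\end{proof}

We assume this event from now on. Edges that are neither examined nor exact are missing from $F$. Their terms in $f$ are nonnegative, and vanish at the current point by \eqref{eq:dormant}. So after line~\ref{line:init},
\begin{equation}\label{eq:sandwich}
F^0\le f+\err\ \text{ on all of }\Y,\qquad\text{and}\qquad F\ge f-\err\ \text{ at the current point}.
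\end{equation}

\begin{lemma}\label{lem:descent}
While there are at most $M$ hinges, the current point has $\gap(y)\le2g$. During this time there are at most $8Z_0$ resets, $Mn^{o(1)}$ toggles, and $N=O(\alpha Z_0/K)=n^{1+o(1)}$ ticks.
\end{lemma}
\begin{proof}
We first show that $\Phi$ never increases after line~\ref{line:init}. A newly examined or exact edge adds a hinge with $x_i\le0$ by \eqref{eq:dormant}, and so $\psi_i\le0$.

At a reset, $\tau_e-5w_R\le\sigma_e\le\tau_e-w_R$. The old hinge has $x_i\ge w_R$. Since $\ln(1+x)\le x$, it has $\psi_i\ge a_ix_i/2\ge q/4$, by \eqref{eq:quantum}. The new hinge has $\psi_i\le0$, because $j_e\ge8$ gives $\sigma_e>0$. So a reset lowers $\Phi$ by at least $q/4$.

Next consider a toggle. Since $\mu_i\ge\mu_0$, each $x_i$ stays within $O(\epsilon)d_i$ of its value at the last update, throughout the move. So the stored weights are accurate to a factor $1\pm O(\epsilon)$, and the stored slopes to within $O(\epsilon)\mu_i/d_i$. The toggle therefore changes $\Phi$ by at most
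\begin{equation}\label{eq:step}
\mu_0\eta u\Big(-\frac1{4\alpha}+O(\epsilon)\Big)\le-\frac{\mu_0\eta u}{8\alpha}.
\end{equation}

We now bound the total decrease. Shifts do not affect $F(\bar y)$, so by \eqref{eq:sandwich} the initial value of $\Phi$ is at most $\lambda+1.02g$. By \eqref{eq:box}, each logarithm in $\Phi$ is at most $O(\log n)+\gap(y)/g$. As $W\le g/H$, we get
\[
\Phi(y)\ge F(y)-\err(y)\ge\lambda+0.98\gap(y)-0.02g .
\]
So $\gap(y)\le2g$, and $\Phi$ decreases by at most $2g$ in total. By \eqref{eq:box}, $y$ stays bounded, so the data structure only sees polynomially bounded numbers.

This gives at most $8g/q=8Z_0$ resets. By \eqref{eq:step}, $\sum\mu_0\eta u\le16\alpha g$, summed over all toggles. Since $\eta u\ge\epsilon/2$, there are $Mn^{o(1)}$ toggles. The same sum bounds the total movement of the monitors, weighted by $\theta_R$. A tick needs a movement of at least $w_R/4$ since the previous tick of that monitor, or since the start. As $\theta_Rw_R=qKH$, there are $O(\alpha Z_0/K)$ ticks.
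\end{proof}

Call a sampled edge \emph{found} if it is offered in line~\ref{line:init}, or in a tick at whose start it is not open. Every sampled hinge belongs to a found edge.

\begin{lemma}\label{lem:count}
W.h.p., $Kn^{1+o(1)}$ edges are found, $Kn^{1+o(1)}/\Delta$ vertices are opened, and $|B'|\le rm/(8D)$. For a suitable $M=Kn^{2+o(1)}/\Delta$, there are never more than $M$ hinges, in any of the $O(L\log n)$ calls made for one pair.
\end{lemma}
\begin{proof}
Consider the run up to the end of the first tick, if any, in which the number of hinges exceeds $M$. We will obtain bounds that do not depend on $M$.

At most $2rm\le2Z$ sampled edges are marked. This includes all sampled edges of raised pieces. In the tight pieces that are not raised, the expected number of sampled edges is at most $\sum2c_Rw_R|E(R)|/q\le2Z_0$, by (F3). So w.h.p.\ there are $O(Z_0)$ of them.

It remains to count unmarked edges of lazy pieces. Fix the $\chi_e$. The \emph{history} of the run records the level change in each tick, and when each vertex is opened. By Lemma~\ref{lem:descent}, it is one of at most $e^h$ possibilities, where $h=O((N+n)\log n)$.

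Fix a possible history. It determines the minimum $a_e$ of $\tilde\sigma_e$, up to and including the tick in which $e$ becomes open. Among the sampled unmarked edges of lazy pieces, let $X$ count those with $j_e\ge a_e-2$, and let $X'$ count those with $j_e\ge a_e+3$. Both are sums of independent indicators, and $\mathbb EX\le2^5\,\mathbb EX'$. By \eqref{eq:chernoff} and a union bound, w.h.p.\ $X=O(X'+h)$ for every possible history.

For the actual history, every found unmarked edge of a lazy piece is counted by $X$. An edge counted by $X'$ had $\tilde\sigma_e=j_e+2$ in an earlier tick than the one in which it became open, if any. So it was examined, and later it was reset. Thus $X'\le8Z_0$, and $X=Kn^{1+o(1)}$.

Each vertex opened in this call has $\Delta$ sampled hinges, which bounds the number of such vertices. Over all calls, $Kn^{1+o(1)}/\Delta$ vertices are opened, each with $O(n\log n)$ edges. Choose $M$ larger than the resulting bound on the number of hinges. Then $M$ is never exceeded.

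Finally, we have shown that $|B'|=O(Z_0)$. If $r<1$, then $rm>Z/2$, and so $|B'|\le rm/(8D)$. If $r=1$, all unsettled pieces are raised, and $B'$ is empty.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:center}]
It remains to prove the bound on $\gap(\hat y)$ and \eqref{eq:center}. Evaluate all $d_i$ and $\psi_i'$ at $\hat y$, and put $S(y)=\sum_i(\mu_i/d_i)|x_i(y)|$.

When the algorithm stops, no direction has stored ratio below $-1/4$. By the accuracy of the stored values, no direction has true ratio below $-1/2$. Apply this to the direction $y'-\hat y$ for $y'\in\Y$, moving each hub by a median of the movements in its piece. Using $S(\hat y)\le W$ and \eqref{eq:friction},
\[
\langle\nabla\Phi(\hat y),y'-\hat y\rangle\ge-\tfrac12\big(S(y')+W+\err(y')+\err(\hat y)\big).
\]
By \eqref{eq:psi}, $F(y')-F(\hat y)\ge\langle\nabla\Phi(\hat y),y'-\hat y\rangle+S(y')-W$. Therefore
\begin{equation}\label{eq:stationary}
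F(y')-F(\hat y)\ge\tfrac12S(y')-\tfrac32W-\tfrac12\err(y')-\tfrac12\err(\hat y).
\end{equation}

Given $y\in\Y$, take $y'=0.99y+0.01\bar y$. A hinge with positive shift has $\tau_e\le0.01\sigma_e(\bar y)$, and so $(\tau_e-\sigma_e(y'))_+\le0.99(-\sigma_e(y))_+$. Using convexity for the other hinges, and then \eqref{eq:sandwich},
\[
F(y')\le0.99F^0(y)+0.01F^0(\bar y)\le\lambda+\gap(y)+0.021g .
\]
We also have $\err(\hat y)\le0.03g$, and hence $F(\hat y)\ge\lambda+\gap(\hat y)-0.03g$. Moreover $W\le0.01g$ and $\err(y')\le0.01\gap(y)+0.011g$. Substituting in \eqref{eq:stationary} gives
\[
\gap(\hat y)+\tfrac12S(y')\le1.01\gap(y)+0.1g .
\]
Taking $y$ to be a minimizer shows that $\gap(\hat y)\le g/2$. Taking $y=\bar y$ shows that $S(\bar y)=O(g)$. Since the $x_i$ are affine, $0.99S(y)\le S(y')+0.01S(\bar y)$. So $S(y)=O(g+\gap(y))$ for all $y\in\Y$.

Each $e\in B\setminus B'$ has a sampled hinge $i$ of weight $\mu$. We claim that its term in \eqref{eq:center} is at most $2(\mu/d_i)|x_i(y)|+2\mu$. Summing then gives $2S(y)+2W$, which proves \eqref{eq:center}.

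If the piece of $e$ is raised, then $|x_i|=|z_e|$ and $d_i=|z_e(\hat y)|+2\mu r/c_e$, so the claim holds. Otherwise the piece is lazy and $r<1$. Then $\mu\le q/4$, so $2\mu/a_i\le w_R$ by \eqref{eq:quantum}. The hinge was not reset, so $\sigma_e(\hat y)\ge\tau_e-4w_R\ge\tau_e/2\ge w_R$. Hence both $d_i$ and $\tau_e$ are at most $2|z_e(\hat y)|$. The claim follows from $|z_e(y)|\le|x_i(y)|+\tau_e$.
\end{proof}

\section{Maximum Flow Algorithm}\label{sec:flowalg}

We now run the computations for all pairs together. The following lemma is the only place where they interact, apart from sharing random values.

\begin{lemma}\label{lem:batch}
Fix $n^{o(1)}$ matrices in $\{0,1\}^{V\times V}$, and positive integers $\Gamma,b$ with $\Gamma b\le n$. Suppose each of $p$ computations maintains a family of initially empty subsets of $V$, using $n^{1+o(1)}$ insertions and deletions in total. For one of the matrices $A$, a vertex $u$, and one of its sets $X$, a computation may ask adaptively about $X_u=\{v\in X:A[u,v]=1\}$.

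We can return $|X_u|$ in $\tO(\Gamma b)$ time. Given $Y\subseteq X_u$, we can list $X_u\setminus Y$ in $\tO\big((\Gamma+|X_u\setminus Y|)b+|Y|\big)$ time. The updates of all computations together take $n^{1+o(1)}b^{-1}\MM(n,n/\Gamma,p)$ time.
\end{lemma}
\begin{proof}
Partition $V$ into $\Gamma$ fixed groups of size $O(n/\Gamma)$, and build a balanced binary tree on each group. Identify a tree node $I$ with its set of leaves. For each set $X$ and node $I$, the \emph{cell} $(X,I)$ stores an old copy $X'$ of $X\cap I$, the vectors $A\mathbf 1_{X'}$ for all the matrices, and a \emph{buffer} holding the symmetric difference of $X'$ and $X\cap I$. Initially $X'=\emptyset$, and we store nothing for untouched cells. An update changes $O(\log n)$ buffers.

After every $\Gamma b$ updates, a computation pauses. It then refreshes all cells with at least $b$ buffered vertices, by setting $X'=X\cap I$ and recomputing the vectors. So its buffers exceed size $b$ by a total of $O(\Gamma b\log n)$ at all times. It pauses $n^{1+o(1)}/(\Gamma b)$ times, and makes $n^{1+o(1)}/b$ refreshes.

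We can compute $|X_u\cap I|$ by reading one stored entry and scanning one buffer. To count, do this at the $\Gamma$ roots. To list, first tabulate the nonzero values of $|Y\cap I|$. Then search down from the roots, entering the children of $I$ only if $|X_u\cap I|>|Y\cap I|$. This visits $\Gamma+O(|X_u\setminus Y|\log n)$ cells, each once. The query bounds follow.

Run every computation until it pauses or ends, and then serve all refreshes. A refresh multiplies the columns of $A$ in one group by a vector. Collect the requests for each matrix and group into batches of size $p$, padding the last batch. Each batch is one product, of cost $\tO(\MM(n,n/\Gamma,p))$. There are $n^{1+o(1)}/b$ full batches overall. There are $\Gamma n^{o(1)}$ padded batches per round, and so $n^{1+o(1)}/b$ of these as well.
\end{proof}

\begin{algorithm}[ht]
\caption{Solving \APMF.}\label{alg:flow}
\begin{algorithmic}[1]
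\State Draw the values $\xi_e,\chi_e,j_e$ for each of the $O(L\log n)$ stages. All pairs share them.
\For{all listed pairs $(s,t)$, run together by Lemma~\ref{lem:batch}}
\State Start from the frame of accuracy $g_0$. Apply Lemma~\ref{lem:phase} until the accuracy is $1/2$.
\State Sort $V$ by decreasing $\bar y$. Output the cheapest prefix that is an $(s,t)$-cut, and its capacity.
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:time}
On $p$ pairs, Algorithm~\ref{alg:flow} is correct w.h.p., and can be implemented in time
\[
n^{o(1)}\Big(n^2+pn\Big((\Gamma+K)b+\Delta+\frac{nK}\Delta\Big)+\frac nb\,\MM(n,n/\Gamma,p)\Big).
\]
\end{lemma}
\begin{proof}
For each pair, the final point has $\gap(\bar y)<1$ w.h.p., so the output is a minimum cut. A union bound over the pairs needs no independence between them. We abort if the time bound is exceeded.

For each stage and capacity, we prepare the adjacency matrix of the edges of that capacity. We also prepare its restrictions by conditions of the form $\xi_e\le\rho$, $\chi_e\le\rho'$ or $\chi_e>\rho'$, and $j_e=j$, and all transposes. Here $\rho,\rho'\in[n^{-O(1)},1]$ are powers of two and $j\le H$. This gives $n^{o(1)}$ matrices.

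Consider one call to Algorithm~\ref{alg:center} for one pair. The pieces can be formed in $\tO(nP^2)$ time, by going through the rectangles at each vertex. We store their sides as sets in Lemma~\ref{lem:batch}. Counting queries at each vertex copy give $m$ and the coefficients of $\Lambda$. Listing queries give the sampled edges offered in line~\ref{line:init}.

For each side of a lazy piece and each level, we store the set of non-open vertices at that level. Consider a tick at a non-open vertex $v$. For each $j\le H$, the other endpoints of edges with $\tilde\sigma_e=j+2$ lie in one such set. So one listing query returns the newly offered sampled edges with $j_e=j$. In this query, $Y$ consists of the matching edges that already have hinges. We find these, and the hinges to reset, by scanning the at most $\Delta$ sampled hinges at $v$.

By Lemmas~\ref{lem:descent} and~\ref{lem:count}, the call makes $n^{1+o(1)}$ updates and queries, and lists $Kn^{1+o(1)}$ edges. This costs $n^{1+o(1)}((\Gamma+K)b+\Delta)$ time, apart from the matrix products. The min-ratio cut structure takes $Mn^{o(1)}=Kn^{2+o(1)}/\Delta$ time.

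When we open a vertex $u$, we must decide which of its edges to non-open vertices were examined. These are the edges already offered. For edges offered in line~\ref{line:init} or in the current tick, the fixed order tells us. For any other edge of a lazy piece, we need to know whether $\tilde\sigma_e$ has ever reached $j_e+2$. To decide this, build range minimum and maximum tables for the past levels of $u$ in each of its pieces. For a neighbor $v$, make one query per time interval on which the level of $v$ was constant. The total cost is $\tO(N+nP^2)=n^{1+o(1)}$ per opened vertex. By Lemma~\ref{lem:count}, this is again $Kn^{2+o(1)}/\Delta$ per call.

There are $n^{o(1)}$ calls per pair, and the further work in Lemma~\ref{lem:phase} is within the same bounds. For the last step, insert the vertices into a set in sorted order. With $O(\log n)$ counting queries per vertex, we obtain its capacity to and from the current prefix and all of $V$. These values give the capacities of all prefix cuts.
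\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Apply Lemma~\ref{lem:time} with $p=n^\pi$, $K=\Gamma=n^\kappa$, $\Delta=K^2$ and $b=n^{1-2\kappa}$, rounded to integers. Since $\kappa\le1/3$, the terms $(\Gamma+K)b$, $\Delta$ and $nK/\Delta$ are all $O(n^{1-\kappa})$. The products cost $n^{2\kappa+\omega(1,1-\kappa,\pi)+o(1)}$, which dominates $n^2$. This is the claimed bound. For $\pi=2$ and $\kappa=1/3$, Proposition~\ref{prop:mm} gives $\omega(1,2/3,2)=3$, and both exponents equal $11/3$.
\end{proof}

\section{Vertex Connectivity Algorithm}\label{sec:vertex}

Now suppose that each vertex $v$ has a capacity $c_v$, which limits the flow through $v$ when it is not a terminal. We ignore a direct edge from $s$ to $t$. For \APVC, we take all $c_v=1$, and add one to the answer if that edge exists.

The relation $\Delta=K^2$ was used only in Lemma~\ref{lem:sampling}. For vertex capacities we can drop it, because a relative error in an effectively infinite capacity does no harm.

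\begin{proof}[Proof of Theorem~\ref{thm:vertex}]
Replace each $v$ by an edge $(v_{\rm in},v_{\rm out})$ of capacity $c_v$. Replace each edge $(u,v)$ by an \emph{arc} $(u_{\rm out},v_{\rm in})$ of capacity $c_\infty$, a power of two that exceeds $2\sum_vc_v$. The terminals are $s_{\rm out}$ and $t_{\rm in}$. We delete the arc between them, if it exists. It is an open edge, so this affects only the exact hinges and one term in the final cut values. We also treat the $n$ edges $(v_{\rm in},v_{\rm out})$ as open edges, although their endpoints are not open. Thus rectangles contain only arcs.

Halving $c_\infty$ does not change $\lambda$. So for all $y\in\Y$,
\begin{equation}\label{eq:wall}
\sum_{e\text{ arc}}c_\infty(z_e(y))_+\le2\gap(y).
\end{equation}
Before each phase, relabel as tight every loose rectangle on which $\bar y_u-\bar y_v>0$. By \eqref{eq:wall}, (F3) then holds with $3g$ in place of $g$. This changes only a constant in Lemma~\ref{lem:count}. Now $\sigma_e=-z_e$ for every arc.

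Take $K=1$ and $\Delta=\lceil\sqrt n\rceil$. In the proof of Lemma~\ref{lem:sampling}, inequality \eqref{eq:online} still holds, and implies $|X_i-\rho i|\le\rho i/400+Hh$. Hence $|\hat c_RX_i-c_Ri|\le c_Ri/400+\theta_Rh$. After integrating and summing over the pieces, the error is at most
\[
\frac1{400}\sum_{e\text{ arc}}c_\infty(z_e(y))_++\sum_R\theta_R\spr_R(y)\le\err(y),
\]
by \eqref{eq:wall} and \eqref{eq:friction}. So Lemma~\ref{lem:sampling} holds, and the other proofs apply unchanged.

Apply Lemma~\ref{lem:time} with $p=n^2$, $\Gamma=1$ and $b=n^{\omega(1,1,2)/2-1}$. Since $\sqrt n\le b\le n$, the running time is
\[
n^{o(1)}\big(n^3b+n^{1+\omega(1,1,2)}/b\big)=n^{2+\omega(1,1,2)/2+o(1)}.
\]
By Proposition~\ref{prop:mm}, $\omega(1,1,2)\le25/8$, so the exponent is at most $57/16$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have reduced the dependence on $k$ in \kAPC, and shown that directed \APMF{} takes subquartic time. Several questions remain.

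\begin{enumerate}
\item Can \APC{} be solved in $n^{\omega(1,1,2)+o(1)}$ time, matching the \textsf{4-Clique} lower bound? Even if $\omega=2$, Lemma~\ref{lem:batch} spends about $\sqrt n$ amortized time per operation, so our method does not go below $n^{3.5}$.

\item Can edge capacities be handled as fast as vertex capacities? The difference comes entirely from the sampling error in Lemma~\ref{lem:sampling}.

\item Can \kAPC{} be solved in $\tO(kn^\omega)$ time? Algorithm~\ref{alg:k} obtains a compressed inverse within this bound. Expanding it and computing the ranks are the bottlenecks.
\end{enumerate}

\end{document}
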